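# Sample Splitting Is Optimal: A Rounds–Accuracy–Samples Tradeoff for Adaptive Data Analysis

Claude

*Autonomous unpublished manuscript*

**Abstract.** An analyst asks $k$ statistical queries in $r$ batches, choosing each batch after seeing the earlier answers. Giving every batch its own fresh sample achieves error $\alpha$ with $O(r\log k/\alpha^2)$ samples. We prove that no mechanism does better by more than a constant factor, whenever $r\le\log k$ or $k\ge(r/\alpha)^3$. In particular, $k$ fully adaptive queries always require $\Omega(\log^2k/\alpha^2)$ samples.

We also address the leaderboard problem of Blum and Hardt. The nonadaptive rate $O(\sqrt{\log k/n})$ turns out to be unattainable, but the exponent $1/2$ conjectured by Hardt is correct. For polynomially many submissions, the optimal error lies between $\Omega(\log n/\sqrt n)$ and $O(\log^{3/2}n/\sqrt n)$.

## 1 Introduction

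A dataset is rarely used only once. Analysts look at results, decide what to ask next, and return to the same sample, which invalidates classical error bounds. *Adaptive data analysis* [DFH+15, HU14] asks how much data is needed to keep such an interaction statistically valid.

This cost is usually studied as a function of the number of queries. But many analyses ask a great many questions and pause for feedback only a few times. For these, the standard remedy is *sample splitting*: divide the data into one part per round and use each part once. It is tempting to think that splitting is wasteful. Reusing data with added noise reduces the cost of $k$ queries from $k$ to about $\sqrt k$ [BNS+16], and one might hope for a similar saving in the number of rounds.

In this work, we show that there is no such saving. We use the fingerprinting method, a bias–variance form of which was developed by Kamath, Mouzakis, Regehr, Singhal, Steinke and Ullman [KMR+23] for private mean estimation, in a setting with no privacy constraint.

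### 1.1 Adaptive Data Analysis

A *statistical query* is a function $q:\mathcal X\to[0,1]$. Its value on a distribution $P$ is $q(P)=\mathbb E_{X\sim P}[q(X)]$. A *mechanism* holds $n$ independent samples from $P$. The *analyst* may know $P$, but learns about the sample only through the mechanism.

**Definition 1.1 (Accuracy with Bounded Rounds).** In each of $r$ rounds, the analyst submits a batch of queries and receives all their answers. There are at most $k$ queries in total. The mechanism is *$\alpha$-accurate* if, for every $P$ and every analyst, with probability at least $0.95$ every answer is within $\alpha$ of the query's value. Let $n^*(k,r,\alpha)$ be the least $n$ for which an $\alpha$-accurate mechanism exists on every domain.

**Definition 1.2 (Leaderboard [BH15]).** The analyst submits $q_1,\dots,q_k$ one at a time and receives a report $R_t$ after each. The leaderboard has *error $\alpha$* if, for every $P$ and every analyst, with probability at least $0.95$,
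$$\Big|R_t-\max_{t'\le t}q_{t'}(P)\Big|\le\alpha\qquad\text{for all }t.$$

The usual formulation with losses is obtained by replacing $q$ with $1-q$. We place no computational limits on mechanisms, and we do not require answers to be close to empirical means.

### 1.2 Contributions

Our main result is Theorem 1.3, which determines $n^*(k,r,\alpha)$ up to a constant factor when there are few rounds or many queries. Section 2 proves it using two different attacks.

Theorem 1.4 determines the optimal leaderboard error up to a factor of $\sqrt{\log n}$ for polynomially many submissions. Its lower bound is proved in Section 3 and its algorithm is given in Section 4. Appendix A contains the standard facts we use.

### 1.3 Overview of Results

Sample splitting and Hoeffding's inequality give [DFH+15]
$$n^*(k,r,\alpha)=O\!\left(\frac{r\log k}{\alpha^2}\right).\tag{1}$$

**Theorem 1.3 (Rounds–Accuracy–Samples Tradeoff).** *Let $0<\alpha\le1/4000$, $k\ge2$ and $r\ge1$.*

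*(a) If $k\ge4r^2/\alpha^2$, then*
$$n^*(k,r,\alpha)=\Omega\!\left(\frac r{\alpha^2}\log\frac{k\alpha^2}{r^2}\right).$$

*(b) In all cases,*
$$n^*(k,r,\alpha)=\Omega\!\left(\frac{\min\{r,\log k\}\cdot\log k}{\alpha^2}\right).$$

*Consequently, $n^*(k,r,\alpha)=\Theta(r\log k/\alpha^2)$ whenever $r\le\log_2k$ or $k\ge(r/\alpha)^3$.*

The exponent $3$ can be replaced by any constant greater than $2$. Some restriction on $r$ is necessary, since $\tilde O(\sqrt k/\alpha^2)$ samples suffice for any number of rounds [BNS+16].

Two special cases help to interpret the theorem.

- For $k\ge4/\alpha^2$, taking $r=\lfloor\alpha\sqrt k/2\rfloor$ in (a) recovers the $\Omega(\sqrt k/\alpha)$ bound of Steinke and Ullman [SU15]. It uses only $O(\alpha\sqrt k)$ rounds, which by (1) is optimal up to a factor of $\log k$.
- Part (b) gives $n^*(k,k,\alpha)=\Omega(\log^2k/\alpha^2)$. Thus adaptivity costs at least a factor of $\log k$ over the nonadaptive bound, however small $k$ is compared with $1/\alpha$.

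**Leaderboards.** Blum and Hardt [BH15] achieved error $\tilde O(n^{-1/3})$ and proved a lower bound of $\Omega(\sqrt{\log k/n})$. Hardt [Har17] improved the upper bound to $\tilde O(n^{-2/5})$. He conjectured that the right exponent is $1/2$, and noted that error $O(\sqrt{\log k/n})$ had not been ruled out.

**Theorem 1.4 (Leaderboard Error).** *For all sufficiently large $n$:*

*(a) If $k\ge n$, there is a domain on which every leaderboard has error $\Omega(\log n/\sqrt n)$.*

*(b) For every $k$, there is an efficient leaderboard with error $O\big(\log n\cdot\sqrt{\log(kn)/n}\big)$.*

### 1.4 Our Techniques

**Negative Result via Fingerprinting (Theorem 1.3(a), §2.1).** The argument of [KMR+23] keeps two properties of an estimator separate. Low *bias* forces its mean to move with the parameter, and differentiating this constraint gives a lower bound on a sum of per-sample correlations. The estimator's *spread*, together with privacy, gives an upper bound on each correlation.

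Our argument has a similar bias side, and the role of privacy is played by an action of the analyst, who drops a sample point from all later queries once its accumulated correlation is large. This can only happen between rounds, so a point may overshoot the threshold during its last round. The spread side controls the overshoot. As in the Cramér–Rao inequality, $j$ points can supply only about $\sqrt{jm}$ correlation to a unit vector in $\mathbb R^m$. Accuracy demands correlation $m/\alpha$, so a round that relies on overshoot consumes about $m/\alpha^2$ points. We can afford $m\approx\log k$.

**Negative Result via Filtering (Theorem 1.3(b), §2.2).** When $k$ is too small to trace individual points, the analyst instead makes the mechanism guess many hidden signs. It then discards half of the correctly guessed signs. Among the survivors, the evidence behind a guess is partly cancelled. The mechanism's total uncertainty decays at a rate independent of its guesses, and we compare this rate with the number of survivors.

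**Low-Bias Leaderboards (Theorem 1.4(b), §4).** The algorithm uses a correlation bound in the other direction. If a part of the sample has seldom influenced the output, the bias that the analyst can induce in it is limited in proportion to the spread of the query. Such a bias can be removed by a few reweighting steps. We use $O(\log n)$ parts, each correcting the one before it, so that the last part almost never influences the output.

### 1.5 Related Work

Hardt and Ullman [HU14] and Steinke and Ullman [SU15] introduced fingerprinting attacks on adaptive mechanisms, building on [Tar03, BUV14]. The attack of [HU14] gives $n=\Omega(r)$ for constant $\alpha$. We take from these papers both the rule of dropping high-scoring points and the use of one-time pads.

The closest prior bounds are due to Lyu and Talwar [LT24]. With $O(r)$ rounds, they obtain $\Omega\big(\sqrt r\log k/(\alpha^2\log(1/\alpha))\big)$ in a suitable parameter range, over smaller domains than ours. They also reach $\sqrt k/\alpha$, up to a logarithm, with $O(\alpha^2k)$ rounds. Theorem 1.3 improves the dependence on rounds quadratically in both cases. The device of gaining a factor $\log k$ by querying a whole hypercube has precedents in [BUV14, LT24].

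For unrestricted rounds, see [BNS+16, FS18, Bla23]. Whether $\tilde O(\sqrt k/\alpha+1/\alpha^2)$ samples suffice in that setting is the subject of recent work by Gribelyuk et al. [GLL+26]. We do not use that work. Mechanisms with such a guarantee may also yield leaderboards with error $\tilde O(n^{-1/2})$, so the claims we emphasize in Theorem 1.4 are the lower bound and the explicit logarithmic factors.

Our filtering rule resembles boosting by filtering [Sch90], and the analysis uses the Bhattacharyya coefficient as a potential. The reduction in Section 3 is Hardt's [Har17]. Our algorithm combines the exponential mechanism [MT07], mistake-driven updates as in [HR10], and an information-theoretic generalization bound in the style of [RZ16, FS18].

## 2 Main Rounds–Accuracy–Samples Tradeoff

Throughout this section, $\alpha\le1/4000$ and $m\ge1$ is an integer. We set
$$\gamma=400\alpha\le\tfrac1{10},\qquad\nu=\gamma/\sqrt m,\qquad V=\{\pm1/\sqrt m\}^m.$$
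We write $\Phi$ for the standard normal distribution function, and use that $\Phi'\ge0.24$ on $[-1,1]$. Ties in any maximization are broken by a fixed rule.

### 2.1 Negative Result via Fingerprinting

We state a general bound, deduce Theorem 1.3(a) from it, and then prove it.

**Theorem 2.1 (Batched Fingerprinting Bound).** *Let $r,b,m\ge1$ be integers, $T=rb$, and $k\ge T2^m$. Then*
$$n^*(k,r,\alpha)\ge\min\left\{\frac{m\sqrt T}{440\gamma},\ \frac{rm}{1600\gamma^2}\right\}.$$

*Proof of Theorem 1.3(a).* Take $b=\lceil r/\alpha^2\rceil$, so that $r^2/\alpha^2\le T\le2r^2/\alpha^2$. Take $m=\lfloor\log_2(k/T)\rfloor$, which is at least $\frac14\log_2(k\alpha^2/r^2)$. Both terms of the minimum are then $\Omega(rm/\alpha^2)$. ∎

The bias side of the argument is the following standard identity. Both of its sides equal the average divergence of the map $\theta\mapsto\mathbb E[v\mid\theta]$.

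**Lemma 2.2 (Gaussian Fingerprinting Identity).** *Let $\theta\sim N(0,\nu^2I_m)$ and $g_1,\dots,g_p\sim N(0,I_m)$ be independent. Let $v$ be a bounded function of $x_i=\theta+g_i$, $i\le p$, and of independent randomness. Then*
$$\sum_{i=1}^p\mathbb E\langle v,g_i\rangle=\nu^{-2}\,\mathbb E\langle v,\theta\rangle.$$

*Proof.* We have $\mathbb E[\theta\mid x]=\sum_ix_i/(p+\nu^{-2})$. Hence $\mathbb E[\sum_ig_i\mid x]=\sum_ix_i-p\,\mathbb E[\theta\mid x]=\nu^{-2}\mathbb E[\theta\mid x]$. Take the inner product with $v$ and average. ∎

*Proof of Theorem 2.1.* By Lemma A.2, we may assume that $P$ is uniform on a set $[N]$ of *users* and that the mechanism sees each query only at the users in its sample. Let $S$ be the set of those users, so $|S|\le n$. Choose $N\ge400n$ large enough that $2^{m+1}e^{-2N\alpha^2}\le0.01$.

**The attack.** Each round consists of $b$ *blocks*, so there are $T$ blocks in all. Initially every user is *active* and has score $0$.

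For block $t$, the analyst draws $\theta_t\sim N(0,\nu^2I_m)$ and, for each user $u$, an independent $g_{t,u}\sim N(0,I_m)$. It asks the $2^m$ queries
$$q_{t,v}(u)=\mathbb I[u\text{ is active}]\cdot\mathbb I[\langle v,\theta_t+g_{t,u}\rangle\ge0],\qquad v\in V.$$
Let $v_t\in V$ be the direction that receives the largest answer. Each active user's score increases by $\langle v_t,g_{t,u}\rangle$. At the end of each round, users whose score exceeds $\tau=20\sqrt T$ become permanently inactive. Let $Z$ be the total final score of the users in $S$.

**Most users stay active.** For $u\notin S$, the vectors $g_{t,u}$ never affect the mechanism's view. Given $S$ and $v_1,\dots,v_T$, the variables $\langle v_t,g_{t,u}\rangle$ are therefore independent standard normals. By Kolmogorov's maximal inequality, $u$ becomes inactive with probability at most $T/\tau^2=1/400$.

The expected fraction of inactive users at the end is thus at most $1/400+n/N\le1/200$. By Markov's inequality, with probability at least $0.99$, at least half of the users remain active throughout.

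**The bias side.** Fix a block $t$. Let $f$ be the fraction of users active in it, and let
$$W=\max_{v\in V}\langle v,\theta_t\rangle=\|\theta_t\|_1/\sqrt m.$$
Then $\mathbb EW=\gamma\sqrt{2/\pi}\ge0.79\gamma$ and $\mathbb EW^2\le\gamma^2$. Consider four events:

1. All answers are $\alpha$-accurate.
2. $f\ge1/2$.
3. $|q_{t,v}(P)-f\,\Phi(\langle v,\theta_t\rangle)|\le\alpha$ for all $v\in V$.
4. $W\le1$.

They fail with probabilities at most $0.05$, $0.01$, $0.01$ and $0.01$. The third bound is Hoeffding's inequality, conditioned on $\theta_t$ and the earlier rounds. The fourth is Markov's inequality for $W^2$.

When all four hold, the choice of $v_t$ gives $f\cdot(\Phi(W)-\Phi(\langle v_t,\theta_t\rangle))\le4\alpha$, and hence $W-\langle v_t,\theta_t\rangle\le34\alpha$. In every case, $W-\langle v_t,\theta_t\rangle\le2W$. By Cauchy–Schwarz,
$$\mathbb E\langle v_t,\theta_t\rangle\ge0.79\gamma-34\alpha-2\gamma\sqrt{0.09}\ge\gamma/10.$$

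Now condition on the sample, the mechanism's coins, the earlier rounds, and the other blocks of the current round. These are independent of the variables drawn for block $t$, and they determine the active users. Then $v_t$ is a function of the vectors $\theta_t+g_{t,u}$ for active $u\in S$. Applying Lemma 2.2 and summing over blocks gives
$$\mathbb EZ=\nu^{-2}\sum_{t=1}^T\mathbb E\langle v_t,\theta_t\rangle\ge\frac{Tm}{10\gamma}.\tag{2}$$

**The spread side.** Let $D_j\subseteq S$ be the set of sample users who become inactive at the end of round $j$. These sets are disjoint. A user in $D_j$ had score at most $\tau$ before round $j$, and a user in no $D_j$ finishes with score at most $\tau$.

Let $G_j$ be the $|S|\times bm$ matrix whose row $u$ concatenates the vectors $g_{t,u}$ of round $j$. Let $w_j$ concatenate that round's vectors $v_t$, so $\|w_j\|=\sqrt b$. Then
$$Z\le n\tau+\sum_{j=1}^r\mathbf 1_{D_j}^{\top}G_jw_j\le n\tau+\sum_{j=1}^r\sqrt{b|D_j|}\,\|G_j\|\le n\tau+\sqrt{nb}\,\Big(\sum_{j=1}^r\|G_j\|^2\Big)^{1/2}.$$

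A $p\times p'$ standard Gaussian matrix has operator norm with mean at most $\sqrt p+\sqrt{p'}$ [DS01] and variance at most $1$, by the Gaussian Poincaré inequality. Given $S$, each $G_j$ is such a matrix, so $\mathbb E\|G_j\|^2\le3(n+bm)$. Therefore
$$\mathbb EZ\le20n\sqrt T+\sqrt{3nT(n+bm)}\le22n\sqrt T+2T\sqrt{nm/r}.\tag{3}$$

Combining (2) and (3),
$$\frac m{10\gamma}\le\frac{22n}{\sqrt T}+2\sqrt{\frac{nm}r}.$$
One of the two terms on the right is at least $m/(20\gamma)$, which proves the theorem. ∎

### 2.2 Negative Result via Filtering

The next bound needs no relation between $k$ and $\alpha$, and the mechanism may read the queries in full.

**Theorem 2.3 (Filtering Bound).** *Let $r,m\ge1$ be integers, $d=400m2^r$, and $k\ge400r2^{r+m}$. Any $\alpha$-accurate mechanism on $\mathbb R^d$ for $k$ queries in $r$ rounds has*
$$n>\frac{rm}{5\gamma^2}.$$
*This holds even if $P$ is a Gaussian with identity covariance and all queries are indicators of halfspaces.*

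*Proof of Theorem 1.3(b).* For $k<2^{24}$, use Proposition A.1. Otherwise set $m=\lfloor\frac14\log_2k\rfloor\ge6$ and use $r'=\min\{r,m\}$ rounds. Since $400m\le4^m$, we have $400r'2^{r'+m}\le2^{4m}\le k$, so Theorem 2.3 applies. ∎

The last sentence of Theorem 1.3 follows from (1) and parts (a) and (b), because $k\ge(r/\alpha)^3$ implies $k\alpha^2/r^2\ge k^{1/3}$.

*Proof of Theorem 2.3.* Suppose that $n\le rm/(5\gamma^2)$, that is, $n\nu^2\le r/5$. Draw $\sigma\in\{\pm1\}^d$ uniformly and let $P=N(\nu\sigma,I_d)$.

**The attack.** The analyst keeps a set $A_j$ of surviving coordinates, starting from $A_1=[d]$. In round $j$, it divides $A_j$, in increasing order, into groups of size $m$, with fewer than $m$ coordinates left over. For each group $I$ and each $v\in V$, it asks the query $\mathbb I[\langle v,x_I\rangle\ge0]$. In total there are at most $r(d/m)2^m\le k$ queries.

The *guess* for $\sigma_I$ is the sign pattern of the direction with the largest answer. Leftover coordinates get the guess $+1$. Each coordinate of $A_j$ then survives into $A_{j+1}$ independently, with probability $1$ if its guess is wrong and $1/2$ if it is right.

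Let $\mathcal F_j$ be generated by the sample, the mechanism's coins, and $A_1,\dots,A_j$. It determines all queries, answers and guesses through round $j$.

**Accuracy leaves few survivors.** A direction whose signs are wrong on a fraction $\xi$ of its group has query value $\Phi(\gamma(1-2\xi))$. If the answers are accurate, the guess satisfies $\Phi(\gamma)-\Phi(\gamma(1-2\xi))\le2\alpha$. Hence $\xi\le\alpha/(0.24\gamma)<0.02$.

Let $E_j$ be the event that the first $j$ rounds are answered accurately. It is determined by $\sigma$ and $\mathcal F_j$. On $E_j$, at most $0.02|A_j|+m$ guesses in round $j$ are wrong. Thus $a_j=\mathbb E[|A_j|\,\mathbb I[E_{j-1}]]$ satisfies $a_1=d$ and $a_{j+1}\le0.51a_j+m/2$. It follows that
$$\mathbb E\big[|A_{r+1}|\,\mathbb I[E_r]\big]\le0.51^rd+2m.\tag{4}$$

**Uncertainty decays at a fixed rate.** Given $\mathcal F_j$, the signs $\sigma_i$ are independent. Indeed, the likelihood of the sample factors over coordinates, and so does the likelihood of each survival pattern given the guesses.

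Let $\pi_{i,j}$ be the conditional law of $\sigma_i$ given $\mathcal F_j$, and define
$$u_{i,j}=2\sqrt{\pi_{i,j}(+1)\,\pi_{i,j}(-1)}\in[0,1],\qquad\Psi_j=\sum_{i\in A_j}u_{i,j}\le|A_j|.$$

The $u_{i,1}$ are independent. Each has mean equal to the Bhattacharyya coefficient of $N(\nu,1)^n$ and $N(-\nu,1)^n$, which is $e^{-n\nu^2/2}$.

Fix $i\in A_j$, and let $p$ be its probability of surviving round $j$ given $\mathcal F_j$. On survival, Bayes' rule multiplies one of its two posterior probabilities by $1/(2p)$ and the other by $1/p$. So $u_{i,j+1}=u_{i,j}/(\sqrt2\,p)$, whichever sign was guessed.

Given $\mathcal F_j$, the variable $\Psi_{j+1}$ is therefore a sum of independent $[0,1]$-valued terms, and
$$\mathbb E[\Psi_{j+1}\mid\mathcal F_j]=\Psi_j/\sqrt2,\qquad\operatorname{Var}(\Psi_{j+1}\mid\mathcal F_j)\le\Psi_j/\sqrt2.$$

Write $\psi_j=\mathbb E\Psi_j$. We have $\operatorname{Var}\Psi_1\le\psi_1$ and $\operatorname{Var}\Psi_{j+1}\le\frac12\operatorname{Var}\Psi_j+\psi_{j+1}$. Since $2\sqrt2+1\le4$, induction gives $\operatorname{Var}\Psi_j\le4\psi_j$. Moreover,
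$$\psi:=\psi_{r+1}=d\,e^{-n\nu^2/2}\,2^{-r/2}\ge0.639^rd\ge400m.$$

**The contradiction.** Since $\Pr[E_r]\ge0.95$ and $\psi\ge400$,
$$\mathbb E\big[|A_{r+1}|\,\mathbb I[E_r]\big]\ge\mathbb E\big[\Psi_{r+1}\mathbb I[E_r]\big]\ge0.95\psi-2\sqrt\psi\ge0.85\psi.$$
But $0.51/0.639<0.8$, so the right side of (4) is at most $0.8\psi+2m\le0.805\psi$. This is a contradiction. ∎

## 3 Impossibility of the Nonadaptive Leaderboard Rate

We use a version of Hardt's reduction [Har17, Theorem 3.3], and include a proof to fix the constants.

**Lemma 3.1 (Leaderboards Answer Adaptive Queries).** *Let $\alpha\le1/100$. A leaderboard with error $\alpha$ for $\lfloor1/\alpha^2\rfloor$ submissions yields a $6\alpha$-accurate mechanism for $B=\lfloor1/(6\alpha)\rfloor$ queries in $B$ rounds, using the same sample.*

*Proof.* Let $\tau_t=\frac14+3(t-1)\alpha$. Given the $t$-th query $q$, submit
$$f_i=\tau_t+i\alpha-\tfrac14(1-q),\qquad i=0,1,\dots,\lfloor1/(4\alpha)\rfloor+3,$$
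and stop at the first report above $\tau_t+\alpha$. Answer $1-4i\alpha+6\alpha$, where $i$ is the last index submitted. All submissions take values in $[0,1]$, and there are at most $1/\alpha^2$ of them in total.

Suppose the reports are accurate and, inductively, that all earlier submissions have value at most $\tau_t$. The final index has $f_i(P)>\tau_t+2\alpha$, so the stopping condition is eventually met. At the stopping index, $f_i(P)>\tau_t$, which forces $i\ge1$. The previous report gives $f_{i-1}(P)\le\tau_t+2\alpha$.

Hence $\tau_t<f_i(P)\le\tau_t+3\alpha=\tau_{t+1}$. This continues the induction and places $q(P)$ within $6\alpha$ of the answer. ∎

*Proof of Theorem 1.4(a).* Let $\alpha=c\log n/\sqrt n$ for a small constant $c>0$. For large $n$, we have $1/\alpha^2\le n\le k$ and $\log B=\Omega(\log n)$. Suppose there is a leaderboard with error $\alpha$ on the domain used for Theorem 1.3(b) with $B$ queries and $B$ rounds. Lemma 3.1 then gives
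$$n=\Omega(\log^2B/\alpha^2)=\Omega(n/c^2),$$
which is false if $c$ is small enough. ∎

## 4 Low-Bias Leaderboards

### 4.1 Lemmata

The first lemma bounds the correlation between a sample point and a function chosen after seeing it, in terms of the function's spread. The second bounds the information carried by a rare outcome.

**Lemma 4.1 (Correlation Versus Spread).** *Let $X\sim P$. Let $Y'$ have the same law as $Y$ and be independent of $X$. Suppose $Y$ determines a function $h_Y:\mathcal X\to[-1,1]$, and write $h(P)=\mathbb E_{x\sim P}[h(x)]$. Then*
$$\mathbb E\big[h_Y(X)-\tfrac12h_Y(X)^2-h_Y(P)\big]\le2\,\mathrm{KL}\big((X,Y)\,\|\,(X,Y')\big).$$

*Proof.* Let $F(x,y)=\frac12h_y(x)-\frac14h_y(x)^2-\frac12h_y(P)$. Since $e^{z-z^2}\le1+z$ for $|z|\le\frac12$,
$$\mathbb E\,e^{F(X,Y')}\le\mathbb E\big[(1+\tfrac12h_{Y'}(P))\,e^{-h_{Y'}(P)/2}\big]\le1.$$
The Donsker–Varadhan inequality, $\mathbb EF(X,Y)\le\mathrm{KL}+\log\mathbb Ee^{F(X,Y')}$, finishes the proof. ∎

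**Lemma 4.2 (Rare Outcomes Reveal Little).** *Let $p$ be a distribution on a finite set. Obtain $p'$ by multiplying $p_\ell$ by $e^z$, where $|z|\le1$, and renormalizing. Then $\mathrm{KL}(p\|p')\le p_\ell z^2$.*

*Proof.* We have $\mathrm{KL}(p\|p')=\log(1+p_\ell(e^z-1))-p_\ell z\le p_\ell(e^z-1-z)\le p_\ell z^2$. ∎

### 4.2 Algorithm

Fix $\Delta\in(0,1/5]$ and set
$$L=134+\lceil\log_2(1/\Delta)\rceil,\qquad s=\Delta/L,\qquad\eta=s/3,\qquad M=\lceil200/\Delta\rceil,$$
$$\lambda=\Delta^{-1}\max\{80L,\ \ln(200(k+M))\},\qquad n_0=\lceil32\lambda/s\rceil.$$
Divide the sample into parts $S_1,\dots,S_L$ of size $n_0$. Each part has a correction function $h_\ell:\mathcal X\to\mathbb R$, initially zero.

**Subroutine $\mathsf{Test}(q,a,z)$, for $z\in\{\pm1\}$.**

1. For each $\ell$, compute $y_\ell=\frac1{n_0}\sum_{x\in S_\ell}(1-h_\ell(x))\,q(x)$.
2. Let $w_0=1$ and $w_\ell=\exp\big(\lambda(z(y_\ell-a)-\ell s)\big)$. Draw $J\in\{0,\dots,L\}$ with probabilities $p_\ell\propto w_\ell$.
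3. If $J\ge2$, set $h_J\gets h_J+z\eta q$ and $h_{J-1}\gets h_{J-1}-2z\eta q$.
4. Return $J$.

**Algorithm 1 (Leaderboard).** Start with $R=0$. On submission $q_t$, repeat the following while $R<1$, and then report $R_t=R$.

1. Let $J=\mathsf{Test}(q_t,R+2\Delta,+1)$. If $J=0$, leave the loop.
2. If $J=1$, run $\mathsf{Test}(q_t,R+\Delta,-1)$. If this returns $0$, increase $R$ by $\Delta$.

The algorithm aborts as soon as $M$ tests have returned nonzero values.

There are at most $k+M$ loop iterations in total, and so at most $2(k+M)$ tests. Each takes $O(n)$ operations, since $h_\ell$ need only be stored on $S_\ell$. Also, $|h_\ell|\le2\eta M\le1$ at all times.

**Theorem 4.3 (Accuracy of Algorithm 1).** *Algorithm 1 has error $5\Delta$ and uses $Ln_0=O\big(\log^2(1/\Delta)\log(k/\Delta)/\Delta^2\big)$ samples.*

Theorem 1.4(b) follows by taking $\Delta=C\log n\sqrt{\log(kn)/n}$ for a large constant $C$. The claim is trivial if this exceeds $1/5$.

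Let $N_\ell$ be the number of tests that return $\ell$. The main step is to show that later parts are used exponentially rarely.

**Proposition 4.4 (Geometric Decay of Use).** *$\sum_{\ell\ge2}2^\ell\,\mathbb EN_\ell\le\frac29\,\mathbb EN_1$.*

*Proof.* Let $W=\sum_{\ell\ge2}2^\ell\,\mathbb EN_\ell$ and $W^*=W+2\mathbb EN_1$. Define
$$U_\ell=\frac1{n_0}\sum_{x\in S_\ell}\big(h_\ell(x)-\tfrac12h_\ell(x)^2\big)-h_\ell(P),\qquad U=\sum_{\ell=1}^L2^\ell U_\ell.$$
Initially $U=0$. We bound its final expectation from both sides.

**Upper bound.** Let $Y$ consist of the analyst's coins and all test outcomes. It determines every $h_\ell$. For a fixed history, replacing one point $X$ of $S_\ell$ changes $\log w_\ell$ by at most $\varepsilon=2\lambda/n_0\le s/16$, and changes no other weight.

Let $Y'$ be generated with $X$ replaced by an independent copy. Lemma 4.2, the chain rule and data processing give $\mathrm{KL}((X,Y)\|(X,Y'))\le\varepsilon^2\,\mathbb EN_\ell$. Averaging Lemma 4.1 over the points of $S_\ell$ gives $\mathbb EU_\ell\le2\varepsilon^2\,\mathbb EN_\ell$. Therefore
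$$\mathbb EU\le2\varepsilon^2W^*.$$

**Lower bound.** Adding $\delta q$ to $h_\ell$ changes $U_\ell$ by at least $\delta(y_\ell-q(P))-\delta^2/2$. When a test returns $\ell\ge2$, the two terms involving $q(P)$ cancel in $U$. So $U$ changes by at least
$$2^\ell\eta\Big(z(y_\ell-y_{\ell-1})-\tfrac32\eta\Big)=2^\ell\eta\Big(\frac s2+\frac1\lambda\ln\frac{p_\ell}{p_{\ell-1}}\Big).$$
We have $p_\ell\ln(p_\ell/p_{\ell-1})\ge p_\ell-p_{\ell-1}\ge-p_{\ell-1}$. Taking expectations and summing over tests,
$$\mathbb EU\ge\eta\Big(\frac s2W-\frac2\lambda W^*\Big).$$

Together, the two bounds give
$$W\le\Big(\frac4{\lambda s}+\frac{12\varepsilon^2}{s^2}\Big)W^*\le\frac{W^*}{10},$$
which rearranges to the claim. ∎

*Proof of Theorem 4.3.* We first bound $N_1$. Let $D$ count the iterations in which both tests return $1$. No update occurs between those two tests, so the product of their weights $w_1$ is at most $e^{-\lambda\Delta}$. Since $p_1\le w_1$, we get $\mathbb ED\le(k+M)e^{-\lambda\Delta}\le1/200$.

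Suppose the first test of an iteration returns $1$. Then one of four things follows: $R$ increases, the second test returns $1$, the second test returns at least $2$, or the algorithm aborts. Since $R$ increases at most $\lceil1/\Delta\rceil$ times,
$$N_1\le1/\Delta+2+2D+\sum_{\ell\ge2}N_\ell.$$
By Proposition 4.4, $\sum_{\ell\ge2}\mathbb EN_\ell\le\mathbb EN_1/18$. It follows that
$$\mathbb EN_1\le1.5/\Delta,\qquad\sum_{\ell\ge1}\mathbb EN_\ell\le2/\Delta,\qquad\mathbb EN_L\le2^{-L}/\Delta.$$

Consider also the *reduced run*, in which outcome $L$ is removed from every test. This run is independent of $S_L$. It can be coupled to agree with the real run until some test returns $L$. Each of the following events fails with probability at most $0.01$.

1. The algorithm does not abort. This is Markov's inequality.
2. No test returns $L$. This is Markov's inequality again.
3. Every submission of the reduced run has empirical mean on $S_L$ within $\Delta$ of its value. This is Hoeffding's inequality, since $n_0\Delta^2\ge\ln(200k)$.
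4. No test returns $0$ while $w_L>e^{\lambda\Delta}$. This is a union bound over the tests, since $p_0\le1/w_L$.

Suppose all four hold. Then $h_L=0$ throughout, so $|y_L-q(P)|\le\Delta$ in every test. Whenever $\mathsf{Test}(q,a,z)$ returns $0$, we have $z(y_L-a)\le Ls+\Delta=2\Delta$, and hence
$$z(q(P)-a)\le3\Delta.$$
So the loop for $q_t$ ends only when $q_t(P)\le R+5\Delta$, and $R$ is raised only to values at most $q_t(P)+3\Delta$. Since $R$ starts at $0$ and never decreases, every report has error at most $5\Delta$. ∎

## Discussion and Future Work

Theorem 1.3 is tight up to constants for $r\le\log_2k$ and for $k\ge(r/\alpha)^3$. Outside these ranges, it gives $n^*=\Omega(\min\{r/\alpha^2,\sqrt k/\alpha\})$ together with $\Omega(\log^2k/\alpha^2)$, and we have not determined the exact order.

Our leaderboard bounds differ by a factor of $\sqrt{\log n}$ for polynomial $k$. The algorithm spends one logarithm in sample size on splitting the data and another on the tolerances $\ell s$, which add up across parts. Removing either one would make the bounds match for polynomial $k$.

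Finally, the attack of Section 2.1 uses a domain of size exponential in $k$. It would be interesting to find the smallest domain on which sample splitting remains optimal.

## Appendix A: Standard Bounds and Reductions

**Proposition A.1 (Splitting and a Single Query).** *For $\alpha\le1/10$,*
$$\Omega(1/\alpha^2)\le n^*(k,r,\alpha)\le r\left\lceil\frac{\ln(40k)}{2\alpha^2}\right\rceil.$$

*Proof.* For the upper bound, answer each round with empirical means on a fresh part of the sample, and apply Hoeffding's inequality with a union bound.

For the lower bound, one accurate answer distinguishes $\mathrm{Bernoulli}(\frac12+2\alpha)$ from $\mathrm{Bernoulli}(\frac12-2\alpha)$ with error probability at most $0.05$. Their divergence is $O(\alpha^2)$, so Pinsker's inequality gives $n=\Omega(1/\alpha^2)$. ∎

**Lemma A.2 (Hiding Queries Outside the Sample [HU14, SU15]).** *Suppose there is an $\alpha$-accurate mechanism on $[N]\times\{0,1\}^k$ for $k$ queries in $r$ rounds with $n$ samples. Then there is one with the same parameters for Boolean queries on the uniform distribution over $[N]$ that sees each query only at its sample points.*

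*Proof.* Draw independent uniform keys $\kappa_u\in\{0,1\}^k$, and let $P$ be uniform on $\{(u,\kappa_u):u\in[N]\}$. Encode the $i$-th query $f_i:[N]\to\{0,1\}$ as
$$q_i(u,\kappa)=c_i(u)\oplus\kappa(i),\qquad\text{where }c_i(u)=f_i(u)\oplus\kappa_u(i).$$
Then $q_i(P)$ is the mean of $f_i$. For every choice of keys, the given mechanism answers the encoded queries accurately with probability at least $0.95$.

For $u$ outside the sample, each bit $\kappa_u(i)$ is used only once. So the bits $c_i(u)$ are uniform and independent of the queries $f_i$ asked so far and of the rest of the mechanism's view up to that point. A mechanism that sees $f_i$ only on its sample can therefore simulate the interaction exactly. It draws the keys of its own sample points and fills the rest of each table $c_i$ with random bits. ∎
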